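\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rad}{\operatorname{rad}}

\numberwithin{equation}{section}

\begin{document}

\title[Orbits on a representation and on its dual]
{A correspondence between the orbits of a linear algebraic group
on a representation and on its dual}
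\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any real or complex linear algebraic group and any representation $V$,
we construct a semi-algebraic bijection between the orbits on $V$ and the
orbits on $V^*$ under which the stabilizers have conjugate Levi subgroups.
This proves Kac's conjecture on orbits with unipotent stabilizer over
algebraically closed fields of characteristic $0$.
It also pairs the adjoint and the coadjoint orbits of every such group so that
paired orbits are homotopy equivalent.
For connected solvable complex groups, the two orbit spaces are piecewise
isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group and $V$ a finite dimensional
representation of $G$. We do not assume that $G$ is reductive or connected.
The orbits of $G$ on $V$ and on the dual $V^*$ may look very different.
For example, the affine group of the line has an open coadjoint orbit and no
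open adjoint orbit. Nevertheless the two sets of orbits have the same size in
several senses. For a finite group and a representation over a finite field,
they have the same cardinality by Brauer's permutation lemma \cite{Br}.
Over $\C$, Pyasetskii \cite{P} used conormal varieties to show that if one of
them is finite, then so is the other, with the same cardinality. His argument
also shows that the two sets always depend on the same number of parameters.
His pairing does not respect stabilizers: for $\C^{\times}$ acting on $\C$, it
matches the origin with the open orbit.

Stabilizers enter in Kac's work on quivers, since a representation is
indecomposable exactly when its automorphism group is unipotent modulo
scalars. We set
\begin{equation}\label{eq:V0}
V_0:=\{v \in V \mid \text{the stabilizer $G_v$ is unipotent}\}.
\end{equation}
Kac conjectured that in characteristic $0$ the sets $V_0$ and $(V^*)_0$ contain
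the same number of orbits and have the same number of parameters
(see the appendix to \cite{K1}, and \cite{K2}).
The consequence for quivers was afterwards obtained by counting points over
finite fields \cite{K2}, \cite{KR}. For indivisible dimension vectors,
Crawley-Boevey \cite{CB} gave an approach by the moment map.
We are not aware of a proof of the conjecture for a general group $G$.

A related question arose for real groups.
Cushman and van der Kallen \cite{CK} classified the adjoint and the coadjoint
orbits of the Poincar\'e group and observed a bijection between the two lists.
Arathoon \cite{A} constructed such a bijection for semidirect products,
provided that one exists for certain subgroups. Under further conditions he
showed that corresponding orbits are homotopy equivalent, and he discussed how
far this extends to other groups.

We treat both problems at once. For every real or complex linear algebraic
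group $G$ and every representation $V$, we construct a semi-algebraic bijection
\begin{equation}\label{eq:intro}
V/G \longrightarrow V^*/G
\end{equation}
such that, if $Gv$ is sent to $G\xi$, then the Levi subgroups of $G_v$ and of
$G_{\xi}$ are conjugate in $G$ (Theorem \ref{thm:main}).
The orbits with trivial Levi subgroup give Kac's conjecture over algebraically
closed fields of characteristic $0$ (Corollary \ref{cor:kac}).
Since the Levi subgroup determines the homotopy type of an orbit, we also get
the bijection between adjoint and coadjoint orbits for all real linear
algebraic groups (Proposition \ref{prop:adjoint}).

The proof dualizes a submodule and the quotient module one after the other.
It is modelled on the partial Fourier transform over a finite field, and it
passes to stabilizers as in the little group method (cf.\ \cite{Ra}, \cite{A}).
These operations lead out of the class of linear actions.
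We therefore work with \emph{pointed modules} and their \emph{admissible
points} (sect.\ \ref{subsect:pointed}), a class which is closed under them and
under duality. The induction ends with a reductive group, where the classical
argument with a Cartan involution applies.

Section \ref{sect:example} contains the applications to coadjoint orbits and
to quivers. Because of the Cartan involution, \eqref{eq:intro} is in general
only semi-algebraic, even for a complex group, and we make no claim about
rational orbits over non-closed fields other than $\R$.
In section \ref{sect:solvable}, we show that for connected solvable complex
groups \eqref{eq:intro} can be chosen to be a piecewise isomorphism of
varieties.

\section{Pointed modules and their admissible points}\label{sect:pointed}

{\it Notation.}

Unless we say otherwise, an \emph{algebraic group} is a subgroup $H$ of some
$\GL_n(\R)$ defined by polynomial equations, and an \emph{$H$-module} is a
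finite dimensional real vector space with a rational representation of $H$.
The stabilizer $H_z$ of a vector $z$ is again an algebraic group.

The unipotent radical $R_u(H)$ is the largest normal subgroup of $H$ consisting
of unipotent matrices. The exponential map is a homeomorphism from its Lie
algebra onto it, and it acts trivially on every simple $H$-module.
The group $H$ is \emph{reductive} if $R_u(H)=1$, or equivalently if every
$H$-module is semisimple.
A \emph{Levi subgroup} of $H$ is a reductive algebraic subgroup $L$ with
$H=L \ltimes R_u(H)$. By Mostow \cite{M2}, Levi subgroups exist and any two are
conjugate under $R_u(H)$.

A map is \emph{semi-algebraic} if its graph is semi-algebraic. It need not be
continuous. We use the following standard facts (\cite[Chaps.\ 2, 4, 6, 9]{D}).
\begin{enumerate}
\item[(S1)]
A set defined by a first order formula over the ordered field $\R$ is
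semi-algebraic.
\item[(S2)]
A semi-algebraic equivalence relation has a semi-algebraic set of
representatives.
\item[(S3)]
(Hardt \cite{H}.) For a semi-algebraic map $t:A \to D$, there is a finite
semi-algebraic partition $D=\coprod_i D_i$ such that, for any $d_i \in D_i$,
there is a semi-algebraic bijection $t^{-1}(D_i) \to D_i \times t^{-1}(d_i)$
over $D_i$.
\item[(S4)]
Semi-algebraic bijections preserve the dimension and the Euler characteristic
$\chi$. Here $\chi$ is the alternating number of cells in a cell decomposition.
\end{enumerate}
An \emph{$H$-set} is an $H$-stable semi-algebraic subset $A$ of an $H$-module.
By (S2), we regard $A/H$ as a semi-algebraic set. It is well defined up to a
canonical semi-algebraic bijection.

\subsection{Technical lemmas}

\begin{defn}\label{defn:type}
Let $H$ be an algebraic group.
\begin{enumerate}
\item
The \emph{type} of a point $z$ of an $H$-set is the $H$-conjugacy class of the
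Levi subgroups of $H_z$. It depends only on the orbit of $z$.
\item
For $H$-sets $A$ and $B$, we write $A \sim_H B$ if there is a semi-algebraic
bijection $A/H \to B/H$ which preserves types.
\end{enumerate}
\end{defn}
Clearly $\sim_H$ is an equivalence relation.

\begin{lem}\label{lem:definable}
Let $A$ and $B$ be $H$-sets. Then the set of pairs $(z,z') \in A \times B$ of
the same type is semi-algebraic.
\end{lem}

\begin{proof}
Let $S \subset \GL_n(\R)$ be an algebraic group. We call a decomposition
$E:\R^n=E_1 \oplus \dots \oplus E_m$ \emph{good} for $S$ if
\begin{enumerate}
\item
the sums $E_1 \oplus \dots \oplus E_i$ form a composition series of the
$S$-module $\R^n$, and
\item
the block diagonal part $\delta(s)$ of every $s \in S$ belongs to $S$.
\end{enumerate}
We set $S(E):=\{s \in S \mid sE_i=E_i \text{ for all } i\}$.
If $E$ is good, then $\delta:S \to S(E)$ is a retraction with kernel $R_u(S)$,
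and each $E_i$ is a simple $S(E)$-module. Hence $S(E)$ is a Levi subgroup.
Conversely, let $L$ be a Levi subgroup of $S$, and split a composition series
of the $S$-module $\R^n$ by $L$-stable subspaces $E_i$.
Then $\delta(lu)=l$ for $l \in L$ and $u \in R_u(S)$.
Hence $E$ is good and $L=S(E)$.

Thus $z$ and $z'$ have the same type if and only if there are $h \in H$ and
good decompositions $E$ for $H_z$ and $E'$ for $H_{z'}$ such that
$hH_z(E)h^{-1}=H_{z'}(E')$.
A decomposition is given by at most $n$ projectors, so this is a first order
condition. The claim follows from (S1).
\end{proof}

\begin{lem}\label{lem:glue}
Let $p:A \to C$ and $q:B \to C$ be equivariant semi-algebraic maps of $H$-sets.
If $p^{-1}(c) \sim_{H_c} q^{-1}(c)$ for every $c \in C$, then $A \sim_H B$.
\end{lem}

\begin{proof}
Let $C' \subset C$ be a semi-algebraic set of representatives of $C/H$.
We choose semi-algebraic sets of representatives $A' \subset p^{-1}(C')$ of
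$A/H$ and $B' \subset q^{-1}(C')$ of $B/H$.
For $c \in C'$, the set $A' \cap p^{-1}(c)$ represents $p^{-1}(c)/H_c$, and
the stabilizers of its points are contained in $H_c$. The same holds for $B'$.

We call two points of $A' \amalg B'$ equivalent if they have the same image in
$C'$ and the same type. By Lemma \ref{lem:definable} and (S2), the equivalence
classes are the fibers of a semi-algebraic map $t:A' \amalg B' \to D$.
Subgroups which are conjugate in $H_c$ are conjugate in $H$.
Hence our assumption gives, for each $d \in D$, a semi-algebraic bijection
\begin{equation}\label{eq:fiber}
A' \cap t^{-1}(d) \longrightarrow B' \cap t^{-1}(d).
\end{equation}
By (S3), there is a finite partition $D=\coprod_i D_i$ such that both
$t|_{A'}$ and $t|_{B'}$ are trivial over each $D_i$.
Using \eqref{eq:fiber} at one point of each $D_i$, we get a semi-algebraic
bijection $A' \to B'$ over $D$. It preserves types.
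\end{proof}

The next lemma is a consequence of Mostow's theorem on self-adjoint groups.
We prove it in section \ref{sect:appendix}.

\begin{lem}\label{lem:reductive}
Let $L$ be a reductive algebraic group and $V$ an $L$-module.
Then $V \sim_L V^*$.
\end{lem}

\subsection{Pointed modules}\label{subsect:pointed}

\begin{defn}
A \emph{pointed $H$-module} is a triple $\W=(W,e,\varepsilon)$, where $W$ is an
$H$-module, and $e \in W$, $\varepsilon \in W^*$ are non-zero $H$-invariant
elements with $\varepsilon(e)=0$.
Its \emph{core} is the $H$-module $\ker \varepsilon/\R e$.
Its \emph{dual} is $\W^{\vee}:=(W^*,\varepsilon,e)$.
\end{defn}
We have $\W^{\vee\vee}=\W$, and the core of $\W^{\vee}$ is dual to the core of
$\W$. We set
\begin{equation}
X(\W):=\varepsilon^{-1}(1)/\R e \subset W/\R e.
\end{equation}
This is an affine space under the core, and $H$ acts on it by affine
transformations.

\begin{defn}
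A point $x \in X(\W)$ is \emph{admissible} if $H_x$ fixes a lift $w \in W$ of
$x$. We denote the set of admissible points by $X^{\circ}(\W)$.
\end{defn}
Since $e$ is invariant, the condition does not depend on the lift.
By (S1), $X^{\circ}(\W)$ is an $H$-set.

\begin{rem}\label{rem:lift}
A reductive subgroup $R \subset H_x$ always fixes $w$. Indeed
$\R e \oplus \R w$ is a semisimple $R$-module whose composition factors are
trivial.
\end{rem}

\begin{ex}\label{ex:split}
For an $H$-module $V$, let $V^+$ be the pointed module
$(\R e \oplus V \oplus \R f,e,\varepsilon)$, where $H$ fixes $e$ and $f$, and
$\varepsilon$ is the coefficient of $f$.
Then $(V^+)^{\vee} \cong (V^*)^+$, every point is admissible, and
\begin{equation}
X^{\circ}(V^+)=V,\qquad X^{\circ}((V^+)^{\vee})=V^*.
\end{equation}
\end{ex}

\subsection{The correspondence attached to a submodule}\label{subsect:corr}

Let $\W=(W,e,\varepsilon)$ be a pointed $H$-module and $W'$ a submodule with
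$\R e \subset W' \subset \ker \varepsilon$. We set
\begin{equation}
Y:=\varepsilon^{-1}(1)/W',\qquad Z:=\{\eta \in (W')^* \mid \eta(e)=1\}.
\end{equation}
Projection and restriction give equivariant maps
\begin{equation}
\pi:X(\W) \to Y,\qquad \varpi:X(\W^{\vee}) \to Z.
\end{equation}
Let $(y,\eta) \in Y \times Z$, and let $w \in W$ be a lift of $y$.
For $h \in H_y \cap H_{\eta}$ we have $hw-w \in W'$.
The number $\eta(hw-w)$ does not depend on $w$, because $\eta(hw'-w')=0$ for
$w' \in W'$. Hence we get an $H$-set
\begin{equation}\label{eq:P}
P:=\{(y,\eta) \in Y \times Z \mid
\eta(hw-w)=0 \text{ for all } h \in H_y \cap H_{\eta}\}.
\end{equation}
We denote its fibers by $P_y \subset Z$ and $P^{\eta} \subset Y$.

For $y \in Y$, we have a pointed $H_y$-module with core $W'/\R e$:
\begin{equation}
\W_y:=(W' \oplus \R w,\,e,\,\varepsilon).
\end{equation}
For $\eta \in Z$, we have $W'=\ker \eta \oplus \R e$. Hence we have a pointed
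$H_{\eta}$-module with core $\ker \varepsilon/W'$:
\begin{equation}
\W^{\eta}:=(W/\ker \eta,\,e,\,\varepsilon).
\end{equation}

\begin{lem}\label{lem:fibers}
\begin{enumerate}
\item
For $y \in Y$, we have identifications of $H_y$-sets
\begin{equation}
X^{\circ}(\W_y)=X^{\circ}(\W) \cap \pi^{-1}(y),\qquad
X^{\circ}((\W_y)^{\vee})=P_y.
\end{equation}
\item
For $\eta \in Z$, we have identifications of $H_{\eta}$-sets
\begin{equation}
X^{\circ}(\W^{\eta})=P^{\eta},\qquad
X^{\circ}((\W^{\eta})^{\vee})=X^{\circ}(\W^{\vee}) \cap \varpi^{-1}(\eta).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $X(\W_y)=(w+W')/\R e=\pi^{-1}(y)$.
The stabilizer in $H$ of a point of $\pi^{-1}(y)$ lies in $H_y$, so the two
notions of admissibility agree.

The kernel of the restriction map $(W' \oplus \R w)^* \to (W')^*$ is
$\R \varepsilon$. Hence $X((\W_y)^{\vee})=Z$.
Let $\xi \in (W' \oplus \R w)^*$ be a lift of $\eta \in Z$ and let
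$h \in H_y \cap H_{\eta}$. The forms $\xi \circ h$ and $\xi$ agree on $W'$.
So they are equal if and only if $\xi(hw)-\xi(w)=\eta(hw-w)$ vanishes.
Thus $\eta$ is admissible if and only if $(y,\eta) \in P$.

(2) Since $\ker \eta \oplus \R e=W'$, we have $X(\W^{\eta})=Y$.
An element $h \in H_y \cap H_{\eta}$ fixes $w$ modulo $\ker \eta$ if and only
if $\eta(hw-w)=0$. This is the first identification.

A form $\xi \in W^*$ vanishes on $\ker \eta$ and satisfies $\xi(e)=1$ if and
only if $\xi|_{W'}=\eta$. Hence $X((\W^{\eta})^{\vee})=\varpi^{-1}(\eta)$.
The stabilizers of the points of this set lie in $H_{\eta}$, so again the two
notions of admissibility agree.
\end{proof}

\subsection{The case where the core is simple}

\begin{prop}\label{prop:simple}
Let $\W$ be a pointed $H$-module whose core $V$ is zero or simple, and let $L$
be a Levi subgroup of $H$. Then one of the following holds.
\begin{enumerate}
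\item
$X^{\circ}(\W)$ and $X^{\circ}(\W^{\vee})$ are both empty.
\item
Each of $X^{\circ}(\W)$ and $X^{\circ}(\W^{\vee})$ is a single orbit, whose
type is the class of $L$.
\item
$R_u(H)$ acts trivially on $W$, and $\W \cong V^+$.
\end{enumerate}
\end{prop}

\begin{proof}
We set $U:=R_u(H)$. As a pointed $L$-module, we may identify $\W$ with
$V^+$, so that $W=\R e \oplus V \oplus \R f$.
Since $U$ acts trivially on the core, there are maps $a:U \to V$, $b:U \to V^*$
and $c:U \to \R$ such that
\begin{equation}\label{eq:action}
u(f+v)=f+\bigl(v+a(u)\bigr)+\bigl(c(u)+\langle b(u),v \rangle\bigr)e,
\qquad v \in V.
\end{equation}
Let $e^* \in W^*$ be the coefficient of $e$. Then
\begin{equation}\label{eq:coaction}
(e^*+\phi) \circ u=
e^*+\bigl(\phi+b(u)\bigr)+\bigl(c(u)+\langle \phi,a(u) \rangle\bigr)\varepsilon,
\qquad \phi \in V^*.
\end{equation}
The points of $X(\W)$ and of $X(\W^{\vee})$ are uniquely represented by the
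elements $f+v$ and $e^*+\phi$, respectively.

The maps $a$ and $b$ are continuous $L$-equivariant homomorphisms, and
\begin{equation}\label{eq:cocycle}
c(uu')=c(u)+c(u')+\langle b(u),a(u') \rangle.
\end{equation}
Since $U$ is the image of its Lie algebra under the exponential map, $a(U)$ and
$b(U)$ are linear subspaces. They are $L$-stable, and $V$ is zero or simple as
an $L$-module. Hence each of $a$ and $b$ is zero or surjective.

(I) Assume that $a=0$ and $b=0$. Then $U$ fixes every point of $X(\W)$ and of
$X(\W^{\vee})$. If $c \ne 0$, then no point is admissible by \eqref{eq:action}
and \eqref{eq:coaction}, and (1) holds. If $c=0$, then (3) holds.

(II) Assume that $a \ne 0$ or $b \ne 0$. After exchanging $\W$ and
$\W^{\vee}$ if necessary, we may assume that $a \ne 0$.
Then $X(\W)$ is a single orbit. The stabilizer of the class of $f$ is
$L \ltimes \ker a$, and $L$ is a Levi subgroup of it.
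This orbit is admissible if and only if
\begin{equation}\label{eq:cond}
c|_{\ker a}=0.
\end{equation}
It remains to show that $X^{\circ}(\W^{\vee})$ is a single orbit of the same
type if \eqref{eq:cond} holds, and is empty otherwise.

(II-1) Assume that $b=0$. Then $U$ fixes every point of $X(\W^{\vee})$.
By \eqref{eq:coaction}, $U$ fixes $e^*+\phi$ if and only if $c=-\phi \circ a$.
By \eqref{eq:cocycle}, $c$ is a homomorphism. So such a $\phi$ exists if and
only if \eqref{eq:cond} holds, and then it is unique.
In that case, since $U$ is normal in $H$, the uniqueness shows that the
corresponding point of $X(\W^{\vee})$ is fixed by $H$.
Its lift is fixed by $U$, and also by $L$ (Remark \ref{rem:lift}).
Therefore it is the only admissible point, and its type is the class of $L$.

(II-2) Assume that $b \ne 0$. Then $X(\W^{\vee})$ is a single orbit whose type
is the class of $L$, and it is admissible if and only if $c|_{\ker b}=0$.
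Suppose that \eqref{eq:cond} holds. An element $u \in \ker a$ fixes every point
of $X(\W)$, and all these points are admissible. By \eqref{eq:action}, we get
$c(u)+\langle b(u),v \rangle=0$ for all $v \in V$.
Hence $\ker a \subset \ker b$. The induced linear map
$V \cong U/\ker a \to V^*$ is surjective, hence bijective.
Therefore $\ker a=\ker b$ and $c|_{\ker b}=0$.
The converse follows in the same way from \eqref{eq:coaction}.
\end{proof}

\section{A correspondence of orbits}\label{sect:main}

\begin{thm}\label{thm:main}
Let $G$ be a real linear algebraic group and $V$ a $G$-module.
Then there is a semi-algebraic bijection $V/G \to V^*/G$ with the following
property: if $Gv$ is sent to $G\xi$, then the Levi subgroups of $G_v$ and of
$G_{\xi}$ are conjugate in $G$.

More generally, $C \times V \sim_G C \times V^*$ for every $G$-set $C$.
\end{thm}

For a reductive subgroup $R$ of $G$, let $V_{[R]}$ be the set of points of $V$
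whose type is the class of $R$. It is a $G$-set by Lemma \ref{lem:definable}.

\begin{cor}\label{cor:numerical}
\begin{enumerate}
\item
For every $R$, the sets $V_{[R]}/G$ and $(V^*)_{[R]}/G$ have the same
cardinality, the same dimension and the same Euler characteristic.
In particular, $G$ has finitely many orbits on $V$ if and only if it has
finitely many on $V^*$, and then the two numbers are equal.
\item
Corresponding orbits in Theorem \ref{thm:main} are homotopy equivalent.
\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from (S4).
Orbits are locally closed, so $Gv$ is homeomorphic to $G/G_v$.
If $R$ is a Levi subgroup of $G_v$, then $G/R \to G/G_v$ is a fiber bundle with
contractible fiber $R_u(G_v)$. Hence $Gv$ is homotopy equivalent to $G/R$,
which proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We shall prove that
\begin{equation}\label{eq:claim}
X^{\circ}(\W) \sim_H X^{\circ}(\W^{\vee})
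\end{equation}
for every algebraic group $H$ and every pointed $H$-module $\W$.
By Example \ref{ex:split}, this gives $V \sim_G V^*$.
Applied to the groups $G_c$, $c \in C$, it also gives the last assertion of the
theorem, by Lemma \ref{lem:glue}.
We use induction on the dimension of the core, for all groups $H$ at once.

(I) Assume that the core $V$ is zero or simple.
In cases (1) and (2) of Proposition \ref{prop:simple}, \eqref{eq:claim} is
clear. In case (3), the two $H$-sets are $V$ and $V^*$, and their $H$-orbits
are the $L$-orbits. For a point $z$ of either set we have
$H_z=L_z \ltimes R_u(H)$, so a Levi subgroup of $L_z$ is a Levi subgroup of
$H_z$. Hence \eqref{eq:claim} follows from Lemma \ref{lem:reductive}.

(II) Otherwise there is a submodule $W'$ with
$\R e \subsetneq W' \subsetneq \ker \varepsilon$.
We use the notation of sect.\ \ref{subsect:corr}.
The cores of $\W_y$ and $\W^{\eta}$ have smaller dimension than the core of
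$\W$. By the induction hypothesis and Lemma \ref{lem:fibers}, we have
\begin{equation}
\begin{aligned}
X^{\circ}(\W) \cap \pi^{-1}(y) &\sim_{H_y} P_y && (y \in Y),\\
X^{\circ}(\W^{\vee}) \cap \varpi^{-1}(\eta) &\sim_{H_{\eta}} P^{\eta}
&& (\eta \in Z).
\end{aligned}
\end{equation}
We apply Lemma \ref{lem:glue} first over $Y$ and then over $Z$, and obtain
\begin{equation}
X^{\circ}(\W) \sim_H P \sim_H X^{\circ}(\W^{\vee}).
\end{equation}
This completes the proof. \qed

\subsection{The case of complex groups}

Let $G \subset \GL_n(\C)$ be a complex linear algebraic group and $V$ a complex
rational representation. We regard $G$ as a real algebraic subgroup of
$\GL_{2n}(\R)$. Taking the real part identifies the complex dual of $V$ with
its real dual. Stabilizers are complex algebraic groups, and their complex Levi
subgroups are Levi subgroups in the real sense.
Hence Theorem \ref{thm:main} holds for $(G,V)$ as it stands.

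For a $G$-stable constructible subset $A$ of $V$, let $A_s$ be the union of the
orbits in $A$ of complex dimension $s$. The \emph{number of parameters} of $A$
is
\begin{equation}
\mu(A):=\max_s\,(\dim_{\C}A_s-s).
\end{equation}
By the formula for the dimension of fibers, the semi-algebraic set $A/G$ has
dimension $2\mu(A)$.

\begin{cor}[Kac's conjecture]\label{cor:kac}
Let $G$ be a linear algebraic group over an algebraically closed field $k$ of
characteristic $0$, and $V$ a rational representation of $G$.
Then the sets $V_0$ and $(V^*)_0$ of \eqref{eq:V0} contain the same number of
orbits, and $\mu(V_0)=\mu((V^*)_0)$.
\end{cor}

\begin{proof}
For $k=\C$, this is Corollary \ref{cor:numerical} (1) with $R=\{1\}$.
In general, $(G,V)$ is defined over a countable algebraically closed subfield
of $k$, which we embed in $\C$.
The set $V_0$ is defined by a first order formula. Hence it is constructible,
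and its formation commutes with extensions of algebraically closed fields.
Such extensions preserve $\mu$, and they preserve the number of orbits when it
is finite. If that number is infinite, then $\mu>0$, and the set of orbits has
the cardinality of $k$.
\end{proof}

\section{Examples}\label{sect:example}

\subsection{Adjoint and coadjoint orbits}

Applying Theorem \ref{thm:main} and Corollary \ref{cor:numerical} to the Lie
algebra of $G$, we get the following.

\begin{prop}\label{prop:adjoint}
For every real linear algebraic group, there is a semi-algebraic bijection
between the adjoint orbits and the coadjoint orbits such that corresponding
orbits have the same type. In particular, they are homotopy equivalent.
\end{prop}

\begin{ex}
Let $G=\R^{\times} \ltimes \R$ be the affine group of the line.
Its adjoint action is $(a,b)\cdot(s,t)=(s,at-bs)$.
The origin and the lines $s=s_0$, $s_0 \ne 0$, are the orbits of type
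$\R^{\times}$. The remaining orbit is $\{s=0,\ t \ne 0\}$, with unipotent
stabilizer $\R$.
In the coadjoint representation, the orbits of type $\R^{\times}$ are the fixed
points, which form a line. The complement of this line is one orbit, with
trivial stabilizer.
Thus no bijection preserves the dimensions of the orbits, and the Levi
subgroups in Theorem \ref{thm:main} cannot be replaced by the whole
stabilizers.
\end{ex}

\subsection{Representations of quivers}

Let $Q$ be a finite quiver, $d$ a dimension vector and $k=\R$ or $\C$.
The group $\GL(d):=\prod_i \GL_{d_i}(k)$ acts on
\begin{equation}
\Rep(Q,d):=\bigoplus_{i \to j}\Hom(k^{d_i},k^{d_j}).
\end{equation}
For a finite dimensional division algebra $D$ over $k$, let $\Ind(Q,d)_D$ be
the set of isomorphism classes of representations $M$ of dimension $d$ with
$\End(M)/\rad \End(M) \cong D$. The union of these semi-algebraic sets is the
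set of indecomposable representations.
We set $\Ind(Q,d)_D:=\emptyset$ if $d$ has a negative entry.

\begin{prop}\label{prop:quiver}
\begin{enumerate}
\item
If $Q'$ is obtained from $Q$ by reversing some arrows, then there is a
semi-algebraic bijection $\Ind(Q,d)_D \to \Ind(Q',d)_D$.
\item
Let $i$ be a vertex without loops and $s_i$ the reflection at $i$.
If $d$ is not the simple root at $i$, then there is a semi-algebraic bijection
$\Ind(Q,d)_D \to \Ind(Q,s_i d)_D$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By the trace pairing, we may write $\Rep(Q,d)=C \times V$ and
$\Rep(Q',d)=C \times V^*$.
By Wedderburn's principal theorem, $\End(M)=A \oplus \rad \End(M)$ for a
semisimple subalgebra $A$. Then $A^{\times}$ is a Levi subgroup of the
stabilizer $\Aut(M)$, and $A$ is the linear span of $A^{\times}$.
Hence the type of $M$ determines $\End(M)/\rad \End(M)$, and the claim follows
from Theorem \ref{thm:main}.

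(2) By (1), we may assume that $i$ is a sink. Let $Q'$ be the quiver obtained
by reversing the arrows at $i$. The reflection functor of \cite{BGP} gives a
bijection $\Ind(Q,d)_D \to \Ind(Q',s_i d)_D$. It is semi-algebraic by (S1),
since it replaces the space at $i$ by the kernel of the sum of the incoming
maps. We conclude by using (1) again.
\end{proof}

\begin{rem}
For $k=\C$, the proposition shows that the number of indecomposable
representations and their number of parameters do not depend on the
orientation and are invariant under reflections. This is the step of Kac's
theorem which is proved in \cite{K2}, \cite{KR} by reduction to finite fields.
The proof above stays in characteristic $0$ and applies to divisible dimension
vectors as well.
\end{rem}

\section{Orbits of solvable groups}\label{sect:solvable}

In this section, groups and modules are complex.
Let $A$ be a $G$-stable constructible subset of a $G$-module.
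By Rosenlicht's theorem \cite{Ro} and noetherian induction, $A$ is a finite
disjoint union of $G$-stable locally closed subsets which have geometric
quotients. We give $A/G$ the structure of the disjoint union of these
quotients. A map is \emph{constructible} if its graph is constructible.
In characteristic $0$, a constructible bijection is a \emph{piecewise
isomorphism}, that is, it restricts to isomorphisms between the parts of finite
partitions into locally closed subvarieties.
In particular $A/G$ is well defined up to piecewise isomorphism.

\begin{thm}\label{thm:solvable}
Let $G$ be a connected solvable complex linear algebraic group and $V$ a
$G$-module. Then there is a piecewise isomorphism $V/G \to V^*/G$ which
preserves types.
\end{thm}

\begin{proof}
By the Lie--Kolchin theorem, there is a $G$-stable flag
$0=F_0 \subset F_1 \subset \dots \subset F_n=V$ with $\dim F_j=j$.
Following \eqref{eq:P}, we set
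\begin{equation}
P_j:=\{(y,\eta) \in V/F_j \times F_j^* \mid
\eta(gv-v)=0 \text{ for all } g \in G_y \cap G_{\eta}\},
\end{equation}
where $v \in V$ is a lift of $y$. These sets are constructible and $G$-stable,
$P_0=V$ and $P_n=V^*$. Hence it is enough to compare $P_{j-1}$ with $P_j$.
Both map to the $G$-module $C:=V/F_j \times F_{j-1}^*$, and their fibers are
contained in affine lines.

Let $c=(y,\eta) \in C$, and let $v$ be a lift of $y$.
Inside $V^+=\C e \oplus V \oplus \C f$ we form the subquotient
\begin{equation}
\bigl(\C e \oplus F_j \oplus \C(f+v)\bigr)\big/
\{v'-\eta(v')e \mid v' \in F_{j-1}\}.
\end{equation}
It is a complex pointed $G_c$-module $\W_c$ with core $F_j/F_{j-1}$.
The computation in Lemma \ref{lem:fibers} identifies the fibers of $P_{j-1}$
and $P_j$ over $c$ with $X^{\circ}(\W_c)$ and $X^{\circ}(\W_c^{\vee})$.
Proposition \ref{prop:simple} holds over $\C$, with the same proof.
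So there are the following possibilities.
\begin{enumerate}
\item[(a)]
Both fibers are empty.
\item[(b)]
Both fibers are single $G_c$-orbits, of the same type.
\item[(c)]
Both fibers are lines. For suitable origins, $G_c$ acts on them by characters
$\kappa$ and $\kappa^{-1}$. We denote the order of $\kappa(G_c)$ by
$m \leq \infty$.
\end{enumerate}
The case is determined by the number of $G_c$-orbits in a fiber, and $m$ is the
largest cardinality of such an orbit. The finite members of a constructible
family have bounded cardinality. Hence the cases and the values of $m$ divide
$C$ into finitely many $G$-stable constructible subsets.
We fix one of them, say $S$. Let $P$ be the part of $P_{j-1}$, or of $P_j$,
lying over $S$.

(I) In case (a) there is nothing to prove. In case (b), $P/G \to S/G$ is a
constructible bijection for both choices of $P$.
In case (c) with $m=\infty$, each fiber consists of a fixed point and an open
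orbit, with stabilizers $G_c$ and $\ker \kappa$. So for both choices, $P/G$ is
the union of two constructible sets which map bijectively to $S/G$.
In these cases we get the required bijection at once.

(II) We treat case (c) with $m<\infty$.
Let $t$ be a linear function on the module containing $P$ which is not constant
on the fibers over $C$. If $m>1$, let $o_c$ be the unique $G_c$-fixed point of
the fiber over $c \in S$. On this fiber we set
\begin{equation}
\varphi_c(z):=
\begin{cases}
t(z), & m=1,\\
(t(z)-t(o_c))^m, & m>1.
\end{cases}
\end{equation}
The function $\varphi_c$ induces a bijection from the set of $G_c$-orbits in
the fiber to $\C$.

By noetherian induction on $S/G$, there is a constructible subset
$\Sigma \subset S$ which meets every orbit in a non-empty finite set. Let $N$
bound the cardinalities of these sets.
For a polynomial $\alpha$ on $C$ and a point $z \in P$ over $c_0 \in S$, we set
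\begin{equation}
\Phi_{\alpha}(z):=\sum_{c \in \Sigma \cap Gc_0}\alpha(c)\,\varphi_c(g_c z),
\end{equation}
where $g_c \in G$ is any element with $g_c c_0=c$.
This is a well-defined $G$-invariant constructible function.
The element $g_c$ gives an affine isomorphism of fibers, which sends $o_{c_0}$
to $o_c$ if $m>1$. Hence
\begin{equation}
\varphi_c(g_c z)=\lambda_c\,\varphi_{c_0}(z)+\nu_c,
\end{equation}
where $\lambda_c \ne 0$, and $\nu_c=0$ if $m>1$.
The monomials of degree less than $N$ span the functions on any set of at most
$N$ points. So $\sum_c \alpha(c)\lambda_c \ne 0$ for one of these monomials,
and then $\Phi_{\alpha}$ is not constant on the fiber over $c_0$.

We order these monomials, and let $\Phi(z):=\Phi_{\alpha}(z)$ for the first
$\alpha$ such that $\Phi_{\alpha}$ is not constant on the fiber through $z$.
Then
\begin{equation}
P/G \longrightarrow S/G \times \C,\qquad Gz \longmapsto (Gc_0,\Phi(z))
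\end{equation}
is a constructible bijection. The stabilizer of $z$ is $G_{c_0}$ if $m=1$ or
$\Phi(z)=0$, and it is $\ker \kappa$ otherwise.
This description holds for both choices of $P$, and the theorem follows.
\end{proof}

For a unipotent group, the exponential map identifies the adjoint orbits with
the conjugacy classes. Hence we get the following.

\begin{cor}
For a complex unipotent group, the space of conjugacy classes and the space of
coadjoint orbits are piecewise isomorphic.
\end{cor}

\begin{ex}
For the Heisenberg group of dimension $3$, the conjugacy classes are
parametrized by $\C \amalg (\C^2 \setminus \{0\})$, and the coadjoint orbits by
$\C^2 \amalg (\C \setminus \{0\})$.
\end{ex}

\begin{rem}
We do not know whether Theorem \ref{thm:solvable} holds for all complex groups,
or whether the bijections of Proposition \ref{prop:quiver} can be chosen to be
piecewise isomorphisms.
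For a finite group $G$, the first statement would imply that the fields
$\C(V)^G$ and $\C(V^*)^G$ are isomorphic over $\C$.
\end{rem}

\section{Appendix}\label{sect:appendix}

\subsection{Proof of Lemma \ref{lem:reductive}}

We use the following theorem of Mostow (\cite{M1}, see also
\cite[Thm.\ 1.9]{BH}).

\begin{thm}\label{thm:mostow}
Let $E$ be a finite dimensional real vector space, and let
$R \subset L \subset \GL(E)$ be reductive algebraic groups.
Then there is an inner product on $E$ such that both $R$ and $L$ are stable
under taking adjoints.
\end{thm}

Let $L \subset \GL_n(\R)$ and $V$ be as in Lemma \ref{lem:reductive}.
We regard $L$ as an algebraic subgroup of $\GL(E)$, where $E:=\R^n \oplus V$.
We fix an inner product $(\;,\;)$ on $E$ such that $L$ is stable under the
adjoint $l \mapsto l^t$. Then $\theta(l):=(l^t)^{-1}$ is an algebraic
involution of $L$. The linear isomorphism $\beta:V \to V^*$,
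$\beta(v):=(v,\;\cdot\;)$, satisfies
\begin{equation}
\beta(\theta(l)v)=l\,\beta(v),\qquad l \in L.
\end{equation}
Hence $\beta$ induces a semi-algebraic bijection $V/L \to V^*/L$, and
$L_{\beta(v)}=\theta(L_v)$.
It remains to show that $\theta(R)$ is conjugate to $R$ in $L$ for every
reductive algebraic subgroup $R$ of $L$.

By Theorem \ref{thm:mostow}, there is a positive definite symmetric operator
$p$ such that $R$ and $L$ are stable under the adjoint for the inner product
$(p\,\cdot\,,\,\cdot\,)$. This adjoint is $l \mapsto p^{-1}l^t p$.
Hence $p$ normalizes $L$, and
\begin{equation}\label{eq:conj}
\theta(R)=pRp^{-1}.
\end{equation}
We write $p=\exp T$ with $T$ symmetric.
The normalizer of $L$ in $\GL(E)$ is algebraic, and it contains $\exp(sT)$ for
all integers $s$. A polynomial in the entries of $\exp(sT)$ is a finite sum
$\sum_i c_i e^{\mu_i s}$ with $\mu_i \in \R$. Such a sum vanishes identically
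if it vanishes on the integers.
Therefore $\exp(sT)$ normalizes $L$ for all $s \in \R$.

Let $\mathfrak{l}$ be the Lie algebra of $L$. For $l \in L$, the curve
$l\exp(sT)l^{-1}\exp(-sT)$ lies in $L$. Differentiating at $s=0$, we get
$lTl^{-1}-T \in \mathfrak{l}$.
Thus the class of $T$ in $\End(E)/\mathfrak{l}$ is $L$-invariant.
Since $\End(E)$ is a semisimple $L$-module, we have $T=T_1+T_2$, where
$T_1 \in \mathfrak{l}$ and $T_2$ commutes with $L$.
Then $p=\exp(T_1)\exp(T_2)$, where $\exp(T_1) \in L$ and $\exp(T_2)$
centralizes $L$. By \eqref{eq:conj}, we get
$\theta(R)=\exp(T_1)R\exp(-T_1)$. \qed

\end{document}
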